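\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\F{\mathbb F}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\G{\mathcal G}
\def\HH{\mathcal H}
\def\P{\mathcal P}
\def\RR{\mathcal R}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Det}{Det}
\numberwithin{equation}{section}

\begin{document}

\title[Randomization and determinism]{On randomization of measures of positive entropy by linear cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37B15, 37A35; Secondary 11K16, 37A25}

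\begin{abstract}
A cellular automaton randomizes a measure if the iterates of the measure converge to the uniform Bernoulli measure along a set of times of density one. For linear automata this has been known under assumptions of Markov type or on the decay of Fourier coefficients. We prove that every linear automaton on $\F_p^{\Z^d}$ with at least two terms randomizes every totally ergodic measure of positive entropy, and that almost every configuration has an equidistributed orbit. These are the counterparts in positive characteristic of the theorems of Johnson--Rudolph and Host. The proof rests on the behavior of entropy under addition. We also show that neither assumption can be dropped. In particular, every such automaton preserves a continuum of fully supported weakly mixing measures, so the analog of Furstenberg's $\times2,\times3$ conjecture fails even under weak mixing.
\end{abstract}

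\maketitle

\tableofcontents

\section{Introduction}\label{S1}

Let $p$ be a prime and let $d\ge1$. The compact group $X=\F_p^{\Z^d}$ carries the shifts $(\sigma^vx)_i=x_{i+v}$, $v\in\Z^d$. A \emph{linear cellular automaton} is a map $X\to X$ given by a finite sum
$$
\Phi=\sum_{v\in\Z^d}a_v\sigma^v,\qquad a_v\in\F_p .
$$
It is \emph{nontrivial} if at least two of the coefficients are nonzero. The standard example is Ledrappier's automaton $1+\sigma$ on $\F_2^\Z$.

A nontrivial $\Phi$ preserves the uniform Bernoulli measure $\lambda$. One says that $\Phi$ \emph{randomizes} a measure $\mu$ if $\Phi^n\mu\to\lambda$ as $n\to\infty$ along a set of density one. Some times have to be excluded, because $\Phi^{p^k}$ has no more terms than $\Phi$. The corresponding property of a single configuration is normality: $x$ is \emph{$\Phi$-normal} if its orbit under $\Phi$ is equidistributed for $\lambda$.

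The problem of deciding which measures are randomized goes back to M.~Miyamoto \cite{Mi} and D.~Lind \cite{Li}, who treated product measures (see also \cite{CL}). Convergence of the Ces\`aro means was then proved for Markov measures \cite{MM} and for chains with complete connections and summable decay \cite{FMMN,HMM}. M.~Pivato and R.~Yassawi \cite{PY1,PY2} proved randomization for \emph{harmonically mixing} measures, those whose Fourier coefficients tend to zero as the number of coordinates involved grows. The abelian automata which randomize all such measures are characterized in \cite{HST}. The paper \cite{PY3} treats certain measures on sofic shifts, gives a criterion for $1+\sigma$ in terms of Fourier coefficients, and constructs a randomized measure of entropy zero. A survey can be found in \cite{Pi}.

On the circle no assumption on Fourier coefficients or on the speed of mixing is needed. Let $a,b\ge2$ be multiplicatively independent integers and let $\mu$ be an ergodic $\times a$-invariant measure of positive entropy. Then the images of $\mu$ under $\times b^n$ converge to Lebesgue measure along a set of density one (Johnson and Rudolph \cite{JR}), and $\mu$-almost every number is normal in base $b$ (Host \cite{Hos} for coprime bases, Hochman and Shmerkin \cite{HS} in general). Host's argument does not carry over to automata, since the powers of $1+\sigma$ occupy fewer than $pk$ of the $p^k$ residue classes modulo $\sigma^k$. For automata, positive entropy has been used to classify measures that are already $\Phi$-invariant \cite{HMM,Ei,Sa}. Whether it forces randomization of a totally ergodic measure has, to our knowledge, remained open, even for $1+\sigma$ and measures isomorphic to Bernoulli shifts.

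In this paper we answer this question. Our main result, Theorem~\ref{main}, is the following.
\begin{quote}
\emph{Let $\Phi$ be nontrivial and let $\mu$ be a totally ergodic shift-invariant measure of positive entropy. Then $\Phi$ randomizes $\mu$. Moreover, for every $y\in X$, the configuration $x+y$ is $\Phi$-normal for $\mu$-almost every $x$.}
\end{quote}
Two constructions, valid for every nontrivial $\Phi$, show that both assumptions are needed:
\begin{itemize}
\item There is an ergodic measure of positive entropy which is not randomized. This obstruction is a familiar one.
\item There is a continuum of fully supported, weakly mixing measures, different from $\lambda$, which are invariant under both the shifts and $\Phi$ (Theorem~\ref{weak}).
\end{itemize}
The second construction also shows that entropy cannot be removed from the rigidity theorems quoted above. Jointly invariant measures other than $\lambda$ have been constructed before (see \cite{Ei,RY}), but we know of no nonatomic weakly mixing ones. On the circle, the case of entropy zero is Furstenberg's open conjecture; see \cite{Ho2} for recent progress.

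Our approach has a parallel in the work of V.~Bergelson and T.~Downarowicz \cite{BD} on Rauzy's theorem. They regard a sum as a factor of a joining of the summands, and use an entropy count to separate what is deterministic from what is not. In their setting, which includes linear automata \cite[Section~6.4]{BD}, the two summands are given. In ours they are produced by the automaton: for typical $n$, the leading part of $\Phi^n$ is, at many scales, a sum of two distant translates of an earlier iterate. An entropy count shows that these summands are almost independent given the past, so their biases multiply. A bias which survives at all scales must therefore come from a deterministic quantity. A second entropy count shows that there is no room for so many deterministic quantities.

Three ideas are borrowed. Runs of zeros in the base $p$ expansion of $n$ are exploited in \cite{Li,PY1,PY3}. The fact that long blocks of a stationary process share a sublinear amount of information is used in a similar way, for polar codes, by \c Sa\c so\u glu and Tal \cite{ST}. The passage from conditional distributions to individual orbits follows \cite{HS,Ho1}.

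The paper is organized in the following way. Section~\ref{S2} collects notation and standard facts about entropy. In Section~\ref{S3} we define bias and determinism for infinite linear forms. Section~\ref{S4} contains the two entropy counts and the proof of the main theorem. The negative results, followed by some open problems, are in Section~\ref{S5}.

\section{Background material}\label{S2}

We write $\N_0=\{0,1,2,\dots\}$. Measures are Borel probability measures, and convergence is weak*. Let $\P$ be the ring of all finite sums $f=\sum_vf_v\sigma^v$ with $f_v\in\F_p$, and let $\supp f=\{v:f_v\ne0\}$. In this ring we have the Frobenius identity
\begin{equation}\label{frob}
f^{p^k}=\sum_vf_v\sigma^{p^kv}.
\end{equation}
The characters of $X$ are the functions
$$
\chi_f(x)=\exp\Bigl(\frac{2\pi\sqrt{-1}}p\sum_vf_vx_v\Bigr),\qquad f\in\P,
$$
and $\chi_f(gx)=\chi_{fg}(x)$ for $f,g\in\P$. We put $\hat\mu(f)=\int\chi_f\,d\mu$.

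\begin{defn}
A shift-invariant measure is \emph{totally ergodic} (respectively, \emph{weakly mixing}) if $\sigma^v$ is ergodic (respectively, weakly mixing) for every $v\ne0$.
\end{defn}

\begin{rem}\label{weyl}
Since $\P$ is countable, a diagonal argument shows that $\Phi$ randomizes $\mu$ if and only if $\frac1N\sum_{n<N}|\hat\mu(f\Phi^n)|\to0$ for each $f\neq0$. By Weyl's criterion, $x$ is $\Phi$-normal if and only if $\frac1N\sum_{n<N}\chi_{f\Phi^n}(x)\to0$ for each $f\ne0$.
\end{rem}

Now fix a shift-invariant measure $\mu$. For $S\subset\Z^d$, let $x_S$ be the restriction of $x$ to $S$ and let $\B(S)$ be the $\sigma$-algebra it generates. Shannon entropy and mutual information are denoted by $H$ and $I$; logarithms are natural. Let $Y,Z$ be random variables with finitely many values, let $\xi$ be a function of $Y$ and $\zeta$ a function of $Z$, with $|\xi|,|\zeta|\le1$. Pinsker's inequality (see \cite{CT}), applied conditionally and followed by Jensen's inequality, gives for any $\sigma$-algebra $\A$
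\begin{equation}\label{pinsker}
\bigl\|\E(\xi\zeta|\A)-\E(\xi|\A)\,\E(\zeta|\A)\bigr\|_1\le\sqrt{2I(Y;Z|\A)}.
\end{equation}

Order $\Z^d$ lexicographically, with the last coordinate most significant, and denote this order by $\prec$. For $R\ge1$ let $Q_R=\{-R+1,\dots,0\}^d$. The \emph{past} of this cube is
$$
P_R=\bigcup_{z\prec0}(Q_R+Rz)=\bigcup_{j=1}^d\{i\in\Z^d:\ i_j\le-R,\ \ i_l\le0\text{ for all }l>j\}.
$$
For $d=1$ this is the half-line $(-\infty,-R]$. The second description gives
\begin{equation}\label{past}
\begin{gathered}
P_{R+1}\subset P_R,\qquad P_R-\N_0^d\subset P_R,\qquad -\N_0^d\subset Q_R\cup P_R,\\
\{i:i_d\le-R\}\subset P_R\subset\{i:i_d\le0\}.
\end{gathered}
\end{equation}
We will use the $\sigma$-algebras
$$
\G_R=\B(P_R)\qquad\text{and}\qquad\HH_T=\B(\{i:i_d\le-T\}).
$$
The entropy of a stationary field with finitely many states equals the conditional entropy of one site given its lexicographic past \cite{Co,KW}. Applying this to the field $(x_{Q_R+Rz})_{z\in\Z^d}$, and writing $h=h(\mu)$ for the entropy of the shift action, we have
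\begin{equation}\label{ent}
H(x_{Q_R}|\G_R)=R^dh,\qquad H(x_{Q_R})=R^dh+o(R^d).
\end{equation}

\section{Bias and determinism}\label{S3}

Let $e_1,\dots,e_d$ be the standard basis of $\Z^d$, let $u_j=\sigma^{-e_j}$, and let
$$
\RR=\F_p[u_1,\dots,u_{d-1}][[u_d]].
$$
We write elements of $\RR$ as $\theta=\sum_{i\in\N_0^d}\theta_iu^i$ and think of $\theta$ as the infinite linear form $\sum_i\theta_ix_{-i}$. The \emph{depth} of the monomial $u^i$ is $i_d$. The terms of $\theta$ of depth less than $T$ form a polynomial $\theta^{(T)}\in\P$. For $\theta\ne0$, the \emph{order} $\ord\theta$ is the $\prec$-least $i$ with $\theta_i\ne0$. The order of a product is the sum of the orders.

\begin{defn}
Let $\A$ be a $\sigma$-algebra which contains $\HH_T$ for some $T$. The \emph{bias of $\theta$ given $\A$} is the function
$$
B(\theta|\A)=\bigl|\E(\chi_{\theta^{(T)}}|\A)\bigr|.
$$
\end{defn}

Increasing $T$ multiplies $\chi_{\theta^{(T)}}$ by an $\A$-measurable function of modulus one. So the choice of $T$ is immaterial, and $B(\theta|\A)=|\E(\chi_\theta|\A)|$ when $\theta$ is a polynomial. If $\A\subset\A'$ then
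\begin{equation}\label{mono}
B(\theta|\A)\le\E\bigl(B(\theta|\A')\,\big|\,\A\bigr).
\end{equation}
In particular, the numbers $\beta_T(\theta)=\int B(\theta|\HH_T)\,d\mu$ are nonincreasing in $T$. Their limit $\beta(\theta)$ will be called the \emph{asymptotic bias} of $\theta$.

For each $R$ fix a $\G_R$-measurable version $\kappa_{R,x}$ of the conditional distribution of $x_{Q_R}$ given $\G_R$. Consider the linear forms
$$
\ell_{\theta,R}(\omega)=\sum_{i\in-Q_R}\theta_i\omega_{-i},\qquad\omega\in\F_p^{Q_R}.
$$

\begin{defn}
Let $\Lambda_R(x)$ be the $\F_p$-linear space of all $\theta\in\RR$ such that $\ell_{\theta,R}$ is constant on the support of $\kappa_{R,x}$. We say that $\theta$ is \emph{deterministic at $x$} if $\theta\in\Lambda_R(x)$ for all $R$. The set of such points $x$ is denoted by $\Det(\theta)$.
\end{defn}

Since $-\N_0^d\subset Q_R\cup P_R$, the condition $\theta\in\Lambda_R(x)$ is equivalent, up to a null set, to $B(\theta|\G_R)(x)=1$.

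\begin{lem}\label{shift}
For almost every $x$, all $R\ge1$ and all $v\in\N_0^d$, we have
\begin{enumerate}
\item $\Lambda_{R+1}(x)\subset\Lambda_R(x)$,
\item $u^v\Lambda_R(\sigma^{-v}x)\subset\Lambda_R(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
For given $R$ and $v$ only finitely many coefficients of $\theta$ are involved, so we may fix $\theta$.

(1) The set $\{x:\theta\in\Lambda_{R+1}(x)\}$ belongs to $\G_{R+1}\subset\G_R$. On it, $\ell_{\theta,R+1}$ agrees almost everywhere with a $\G_{R+1}$-measurable function. The difference $\ell_{\theta,R+1}-\ell_{\theta,R}$ is $\G_R$-measurable by \eqref{past}. Hence on this set $\ell_{\theta,R}$ agrees almost everywhere with a $\G_R$-measurable function, which means that $\theta\in\Lambda_R(x)$.

(2) The set $\{x:\theta\in\Lambda_R(\sigma^{-v}x)\}$ belongs to $\B(P_R-v)\subset\G_R$. On it, $\sum_{i\in-Q_R}\theta_ix_{-i-v}$ agrees almost everywhere with a $\G_R$-measurable function. This sum differs from $\ell_{u^v\theta,R}$ by a combination of coordinates indexed by $(-\N_0^d)\setminus Q_R\subset P_R$. We conclude as in (1).
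\end{proof}

Positive entropy limits the number of deterministic forms. Let
$$
O_R(x)=\{\ord\theta:\ 0\ne\theta\in\Lambda_R(x)\}\cap[0,R)^d.
$$
This set depends only on the support of $\kappa_{R,x}$, hence measurably on $x$.

\begin{lem}\label{count}
We have $\int|O_R(x)|\,d\mu(x)\le R^d\bigl(1-\frac h{\log p}\bigr)$.
\end{lem}

\begin{proof}
Series with distinct orders in $[0,R)^d$ give linearly independent forms $\ell_{\theta,R}$. So $\kappa_{R,x}$ is supported on an affine subspace of codimension at least $|O_R(x)|$, and its entropy is at most $(R^d-|O_R(x)|)\log p$. Integrate and use \eqref{ent}.
\end{proof}

\section{Randomization as a consequence of positive entropy}\label{S4}

Throughout this section $\Phi$ is nontrivial and $\mu$ is shift-invariant. Total ergodicity and positive entropy will not be used until Subsection~\ref{4.3}.

\subsection{Passing from iterates to power series}\label{4.1}
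A change of basis in $\Z^d$ affects neither the assumptions nor the conclusions of our theorem.

\begin{lem}\label{form}
In a suitable basis of $\Z^d$ we have $\Phi=a\sigma^D\Psi$, where $a\in\F_p\setminus\{0\}$, $D_d\ge1$, and $\Psi\in\F_p[u_1,\dots,u_d]$ has the form
$$
\Psi=1+cu^m+(\text{terms of depth greater than }m_d),\qquad c\ne0,\quad m_d\ge1.
$$
\end{lem}

\begin{proof}
Choose a surjective homomorphism $\pi_d:\Z^d\to\Z$ which is injective on $\supp\Phi$. After changing its sign if necessary, its maximum on $\supp\Phi$ is positive. Let $D$ be the point where the maximum is attained. Complete $\pi_d$ to a basis $\pi_1,\dots,\pi_d$ of the dual lattice. Adding a large multiple of $\pi_d$ to each $\pi_j$, $j<d$, we arrange that $\pi_j(D-v)\ge0$ for all $j$ and all $v\in\supp\Phi$. Use $\pi_1,\dots,\pi_d$ as coordinates. Then the monomials of $\Psi=a_D^{-1}\sigma^{-D}\Phi$ have exponents in $\N_0^d$ and distinct depths, and there are at least two of them.
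\end{proof}

From now on we use this basis. By \eqref{frob}, $\Psi^{p^r}\equiv1\pmod{u_d^{p^r}}$. Hence $n\mapsto\Psi^n$ extends continuously to the $p$-adic integers $\Z_p$, with values in $\RR$, and $\Psi^n$ modulo $u_d^{p^r}$ depends only on $n$ modulo $p^r$. We equip $\Z_p$ with its Haar measure $dn$. In the next two subsections $F$ is a fixed nonzero element of $\F_p[u_1,\dots,u_d]$.

Let $K$ be the largest exponent of any variable in $\Psi$, and fix $s_1$ with $p^{s_1}\ge4K$. We call $k\geq s_1$ a \emph{gap} of $n=\sum_jn_jp^j\in\Z_p$ if
$$
n_{k-s_1}=\dots=n_{k-1}=0\qquad\text{and}\qquad n_kc=1\text{ in }\F_p.
$$
Almost every $n$ has infinitely many gaps.

\begin{lem}\label{split}
Let $k$ be a sufficiently large gap of $n$, and put $L=p^k$, $M=\lfloor L/2\rfloor$. There is a polynomial $g$, with all exponents in $[0,M)^d$, such that
$$
F\Psi^n\equiv g+u^{Lm}g\pmod{u_d^{L(m_d+1)}}.
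$$
\end{lem}

\begin{proof}
Write $n=n'+Ln''$ with an integer $0\le n'<p^{k-s_1}$ and $n''\equiv n_k\pmod p$. Put $g=F\Psi^{n'}$. The exponents in $\Psi^{n'}$ do not exceed $L/4$, so those in $g$ are less than $M$ when $k$ is large. By the binomial formula, $\Psi^{n''}\equiv1+n_kcu^m=1+u^m\pmod{u_d^{m_d+1}}$. Raise this congruence to the power $L$ and multiply by $g$.
\end{proof}

\subsection{Behavior of bias under addition}\label{4.2}
The first entropy count concerns the joining of the two summands in Lemma~\ref{split}. It says that, given the past, the leading coordinates of the second summand are almost independent of the whole first summand.

\begin{lem}\label{indep}
Fix $R\ge1$. For $L\ge2$ and $M=\lfloor L/2\rfloor$, let
$$
I_L=I\bigl(x_{Q_R-Lm}\,;\,x_{Q_M}\,\big|\,\B(P_R-Lm)\bigr).
$$
Then $I_L\to0$ as $L\to\infty$.
\end{lem}

\begin{proof}
Let $Y=x_{Q_{2M}+Lm}$, and let $z_1\prec\dots\prec z_J$ be the points of $R\Z^d\cap Q_M$. Then $J\ge(M/R)^d$. Translate by $Lm+z_j$. Since $Q_M+z_j\subset Q_{2M}$, we get
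\begin{align*}
I_L&\le I\bigl(x_{Q_R+z_j};Y\,\big|\,\B(P_R+z_j)\bigr)\\
&=H\bigl(Y\,\big|\,\B(P_R+z_j)\bigr)-H\bigl(Y\,\big|\,\B((P_R\cup Q_R)+z_j)\bigr).
\end{align*}
The conditioning sets form a chain
$$
P_R+z_1\subset(P_R\cup Q_R)+z_1\subset P_R+z_2\subset\dots\subset(P_R\cup Q_R)+z_J.
$$
They all lie in $\{i:i_d\le0\}$, which is contained in $P_{2M}+Lm$ because $Lm_d\ge2M$. Summing over $j$ and using \eqref{ent}, we obtain
$$
JI_L\le H(Y)-H\bigl(Y\,\big|\,\B(P_{2M}+Lm)\bigr)=H(x_{Q_{2M}})-(2M)^dh=o(M^d).\qedhere
$$
\end{proof}

It follows that asymptotic bias can only come from determinism.

\begin{prop}\label{bias}
If $n\in\Z_p$ has infinitely many gaps, then $\theta=F\Psi^n$ satisfies
$$
\beta(\theta)\le\mu(\Det(\theta)).
$$
\end{prop}

\begin{proof}
Fix $R,T\ge1$. Let $k$ be a large gap of $n$ with $L=p^k\ge\max\{R,T\}$, and let $g$ be as in Lemma~\ref{split}. Put $\A=\B(P_R-Lm)$. By \eqref{past},
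$$
\HH_{Lm_d+R}\subset\A\subset\HH_T.
$$
The first inclusion and Lemma~\ref{split} give
$$
B(\theta|\A)=\bigl|\E\bigl(\chi_g\cdot(\chi_g\circ\sigma^{-Lm})\,\big|\,\A\bigr)\bigr|.
$$
Here $\chi_g$ is a function of $x_{Q_M}$, while $\chi_g\circ\sigma^{-Lm}$ is a function of $x_{Q_R-Lm}$ multiplied by an $\A$-measurable function of modulus one. So \eqref{mono} and \eqref{pinsker} yield
$$
\beta(\theta)\le\int B(\theta|\A)\,d\mu\le\int B(g|\A)\cdot\bigl(B(g|\G_R)\circ\sigma^{-Lm}\bigr)\,d\mu+\sqrt{2I_L}.
$$
The second factor under the integral is $\A$-measurable, and $B(g|\A)\le\E(B(g|\HH_T)|\A)$ by \eqref{mono}. Moreover $g\equiv\theta\pmod{u_d^L}$, so $g$ and $\theta$ have the same bias given $\HH_T$, and also given $\G_R$. Therefore
\begin{equation}\label{product}
\beta(\theta)\le\int B(\theta|\HH_T)\cdot\bigl(B(\theta|\G_R)\circ\sigma^{-Lm}\bigr)\,d\mu+\sqrt{2I_L}.
\end{equation}

Let $\delta\in(0,1)$ and $C_\delta=\{x:B(\theta|\G_R)(x)>1-\delta\}$. Since $B(\theta|\G_R)\le1-\delta+\delta\mathbf 1_{C_\delta}$, the integral in \eqref{product} is at most $(1-\delta)\beta_T(\theta)+\delta\mu(C_\delta)$. Let $k\to\infty$ along the gaps of $n$, using Lemma~\ref{indep}, and then let $T\to\infty$. We get
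$$
\beta(\theta)\le(1-\delta)\beta(\theta)+\delta\mu(C_\delta),
$$
that is, $\beta(\theta)\le\mu(C_\delta)$. Letting $\delta\to0$ gives $\beta(\theta)\le\mu\{x:\theta\in\Lambda_R(x)\}$. By Lemma~\ref{shift}(1), these sets decrease to $\Det(\theta)$, up to null sets, as $R\to\infty$.
\end{proof}

\subsection{Almost no power of the automaton is deterministic}\label{4.3}
We come to the second entropy count.

\begin{prop}\label{nodet}
Assume that $h>0$ and that $\sigma^{p^sm}$ is ergodic for every $s\ge0$. Then $\mu(\Det(F\Psi^n))=0$ for almost every $n\in\Z_p$.
\end{prop}

\begin{proof}
The set of pairs $(n,x)$ with $x\in\Det(F\Psi^n)$ is measurable, because the condition $F\Psi^n\in\Lambda_R(x)$ is locally constant in $n$. Suppose that it has positive measure. Denote its section at $x$ by $N(x)\subset\Z_p$, and fix $\eps\in(0,\frac13)$. By the Lebesgue density theorem in $\Z_p$, and since there are only countably many balls, there exist $s,n^*\in\N_0$ and a set $A\subset X$ with $\mu(A)>0$ such that, for $x\in A$, the set $N(x)$ has relative measure greater than $1-\eps$ in $n^*+p^s\Z_p$. Put
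$$
G=F\Psi^{n^*},\qquad w=\Psi^{p^s}-1,\qquad\gamma=\ord G,\qquad q=\ord w=p^sm.
$$

\smallskip\noindent{\bf Claim.} \emph{If $x\in A$ and $r\ge1$, then more than $(1-\eps)p^r$ of the points $\gamma+lq$, $0\le l<p^r$, are orders of series deterministic at $x$.}
\smallskip

Indeed, there are more than $(1-\eps)p^r$ elements $j\in\Z_p$, distinct modulo $p^r$, with $n^*+p^sj\in N(x)$. For each of them $G(1+w)^j$ is deterministic at $x$. Let $W$ be a new variable. The series $(1+W)^j\in\F_p[[W]]$ are linearly independent modulo $W^{p^r}$, since they are congruent to monic polynomials of distinct degrees less than $p^r$. By Gaussian elimination, their span contains series $U(W)$ whose orders $l$ take more than $(1-\eps)p^r$ distinct values in $[0,p^r)$. Each $G\cdot U(w)$ is deterministic at $x$ and has order $\gamma+lq$. This proves the Claim.

\smallskip
As $\sigma^q$ is ergodic, there is a $J$ with $\mu\bigl(\bigcup_{0\le j<J}\sigma^{jq}A\bigr)>1-\eps$. Choose $r$ with $J\le\eps p^r$, and let $C$ be an integer larger than all coordinates of $\gamma+p^rq$. Take $R>C$ and an integer point $v\in[0,R-C)^d$. For $x$ in a set of measure greater than $1-\eps$, there is a $j<J$ with $\sigma^{-v-jq}x\in A$. By the Claim and Lemma~\ref{shift}(2), $\Lambda_R(x)$ then contains series of order $v+\gamma+(j+l)q$ for more than $(1-\eps)p^r$ values of $l\in[0,p^r)$. At most $J$ of these values have $j+l\ge p^r$. Hence
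$$
\int\bigl|\{0\le l<p^r:\ v+\gamma+lq\in O_R(x)\}\bigr|\,d\mu(x)\ge(1-\eps)(1-2\eps)p^r\ge(1-3\eps)p^r.
$$
Sum over $v$. Each point of $O_R(x)$ is counted at most $p^r$ times, so
$$
\int|O_R(x)|\,d\mu(x)\ge(1-3\eps)(R-C)^d.
$$
Comparing with Lemma~\ref{count} and letting $R\to\infty$, we find that $h\le3\eps\log p$. Since $\eps$ was arbitrary, $h=0$, a contradiction.
\end{proof}

\subsection{The randomization theorem}\label{4.4}

\begin{thm}\label{main}
Let $\Phi$ be a nontrivial linear cellular automaton on $X=\F_p^{\Z^d}$, and let $\mu$ be a totally ergodic shift-invariant measure of positive entropy.
\begin{enumerate}
\item The automaton $\Phi$ randomizes $\mu$. In fact, for each nonzero $f\in\P$,
$$
\lim_{N\to\infty}\ \sup_{N'\ge0}\ \frac1N\sum_{n=N'}^{N'+N-1}|\hat\mu(f\Phi^n)|=0.
$$
\item For every $y\in X$, the configuration $x+y$ is $\Phi$-normal for $\mu$-almost every~$x$.
\end{enumerate}
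\end{thm}

\begin{proof}
Fix $f\ne0$ and write $f=\sigma^zF$ with $z\in\Z^d$ and $F\in\F_p[u_1,\dots,u_d]$. Then
$$
f\Phi^n=\sigma^{z+nD}\,a^nF\Psi^n.
$$
For $T\ge1$ and $n\in\N_0$, let $b_{T,n}=B(a^nF\Psi^n|\HH_T)$. If $p^r\ge T$, this sequence of functions is periodic in $n$, with period $N_T=(p-1)p^r$. Since $p-1$ and $p^r$ are coprime, its mean is
$$
\eps_T:=\frac1{N_T}\sum_{n<N_T}\int b_{T,n}\,d\mu=\frac1{p-1}\sum_{j=0}^{p-2}\int_{\Z_p}\beta_T(a^jF\Psi^n)\,dn.
$$
By Propositions~\ref{bias} and~\ref{nodet}, applied to the polynomials $a^jF$, each integrand on the right tends to zero almost everywhere as $T\to\infty$. Hence $\eps_T\to0$.

(1) By shift-invariance, $|\hat\mu(f\Phi^n)|\le\int b_{T,n}\,d\mu$. So the upper limit of the expression in (1) is at most $\eps_T$, for every $T$. Now use Remark~\ref{weyl}.

(2) Put $t_n=z_d+nD_d$ and
$$
\xi_n(x)=\chi_{f\Phi^n}(x+y),\qquad\xi_n'=\E\bigl(\xi_n\,\big|\,\B(\{i:i_d\le t_n-T\})\bigr).
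$$
The function $\xi_n-\xi_n'$ is measurable with respect to $\B(\{i:i_d\le t_n\})$. As $D_d\ge1$, it is orthogonal to $\xi_{n'}-\xi'_{n'}$ whenever $n'\ge n+T$. Thus the averages $\frac1N\sum_{n<N}(\xi_n-\xi_n')$ have squared $L^2$-norm at most $8T/N$. They tend to zero almost everywhere along the squares, by the Borel--Cantelli lemma, and hence along all $N$, because the terms are bounded.

The configuration $y$ contributes to $\xi_n$ only a constant factor of modulus one, so $|\xi_n'|=b_{T,n}\circ\sigma^{z+nD}$. Apply the ergodic theorem for $\sigma^{N_TD}$ to each residue class of $n$ modulo $N_T$. It shows that $\frac1N\sum_{n<N}|\xi_n'|$ converges almost everywhere to a function with integral $\eps_T$. Consequently
$$
\int\limsup_{N\to\infty}\Bigl|\frac1N\sum_{n<N}\xi_n\Bigr|\,d\mu\le\eps_T.
$$
Letting $T\to\infty$, we see that the averages of $\xi_n$ tend to zero almost everywhere. Since there are countably many $f$, Remark~\ref{weyl} completes the proof.
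\end{proof}

\begin{rem}
Ergodicity was used only for the maps $\sigma^{p^sm}$, $s\ge0$. For $\Phi=1+\sigma$ on $\F_p^\Z$ it is therefore enough that $h(\mu)>0$ and that $\sigma^{p^s}$ is ergodic for all $s$.
\end{rem}

We record two consequences. The first allows the perturbation $y$ to depend on $x$; it applies, for instance, when $y$ has entropy zero. The second is Host's theorem for formal Laurent series.

\begin{cor}\phantom{.}
\begin{enumerate}
\item Let $\eta$ be a totally ergodic joining of shift-invariant measures $\mu$ and $\nu$ on $X$ with $h(\mu)>h(\nu)$. Then $x+y$ is $\Phi$-normal for $\eta$-almost every $(x,y)$.
\item Let $(x_i)_{i\ge1}$ be a stationary, totally ergodic $\F_p$-valued process of positive entropy, and let $\alpha=\sum_{i\ge1}x_it^{-i}\in\F_p((t^{-1}))$. Almost surely, for every $Q\in\F_p[t]$ with at least two terms, the sequence $(Q^n\alpha)_{n\ge0}$ is equidistributed modulo $\F_p[t]$.
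\end{enumerate}
\end{cor}

\begin{proof}
(1) The distribution $\mu'$ of $x+y$ is totally ergodic. As in \cite[Section~4.2]{BD}, $x$ is a function of the pair $(x+y,y)$, so $h(\mu)\le h(\mu')+h(\nu)$ and $h(\mu')>0$. Apply Theorem~\ref{main} to $\mu'$.

(2) Modulo $\F_p[t]$, multiplication by $t$ is the one-sided shift. Apply Theorem~\ref{main} to $\Phi=Q(\sigma)$ and the two-sided extension of the process.
\end{proof}

\section{Negative results without total ergodicity or entropy}\label{S5}

In this section $\Phi$ is any nontrivial linear cellular automaton, and the basis of $\Z^d$ is arbitrary.

\subsection{Ergodicity does not suffice}
Examples of the following kind are well known (see, e.g., \cite{Ei,Pi}).

\begin{exam}
Let $Y$ be the group of configurations which vanish outside $p\Z^d$, and let $\mu$ be the average of the $p^d$ shifts of its Haar measure. Then $\mu$ is ergodic for the shift action and has entropy $p^{-d}\log p$. By \eqref{frob}, $\Phi^p$ acts on $Y\cong X$ as $\Phi$ acts on $X$, so $\Phi^p\mu=\mu$. Hence $\mu$ is not randomized.
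\end{exam}

\subsection{Weak mixing does not suffice}

\begin{thm}\label{weak}
There is a family $(\mu_t)_{t>0}$ of pairwise distinct measures on $X$, all different from $\lambda$, such that each $\mu_t$ is shift-invariant, $\Phi$-invariant, weakly mixing and fully supported.
\end{thm}

By Theorem~\ref{main}, these measures have entropy zero. They will be obtained by adding together many independent sparse noises, each of which has evolved under $\Phi$ for a different time. Limits of this sort are familiar from the theory of infinitely divisible processes.

Let $\wt(f)=|\supp f|$ and put
$$
S_n=\supp\Phi^n,\qquad Z_k=\sum_{n<p^k}|S_n|.
$$
The growth of such sums was studied by Willson \cite{Wi}; we prove the estimates that we need. Choose an integer $W\ge1$ with $\supp\Phi\subset[-W,W]^d$, and $s_0$ with $p^{s_0}\ge2W$. If $n=n'+p^jn''$ with $0\le n'<p^j$, then \eqref{frob} gives
\begin{equation}\label{supp}
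S_n\subset S_{n'}+p^jS_{n''},\qquad|S_n|\le|S_{n'}|\,|S_{n''}|.
\end{equation}
Equality holds if $n'<p^{j-s_0}$, because then the translates of $S_{n'}$ by $p^j\Z^d$ are disjoint. Hence $Z_{j+k}\le Z_jZ_k\le Z_{j+k+s_0}$. It follows that $\rho=\lim_kZ_k^{1/k}$ exists, that $\rho\ge p$, and that
\begin{equation}\label{growth}
\rho^k\le Z_k\le\rho^{k+s_0}\qquad\text{for all }k.
\end{equation}

\begin{lem}\label{runs}
Fix $s\ge s_0$. Let $Z_r'$ be the sum of $|S_n|$ over those $n<p^r$ whose string of $r$ digits in base $p$ does not contain $s$ consecutive zeros. Then $Z_r'/\rho^r\to0$.
\end{lem}

\begin{proof}
By \eqref{supp}, $Z'_{j+k}\le Z'_jZ'_k$, so it suffices to find one $j$ with $Z_j'<\rho^j$. Suppose that there is none. For $0\le j\le k$, consider the strings which consist, starting from the lowest digit, of a string counted in $Z'_j$, then $s$ zeros, then a string counted in $Z'_{k-j}$. By the case of equality in \eqref{supp}, they contribute exactly $Z'_jZ'_{k-j}$ to $Z_{k+s}$. If one string arises both from $j$ and from $j'>j$, then $j'<j+s$, since its first $j'$ digits do not contain $s$ consecutive zeros. So each string arises from at most $s$ values of $j$, and
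$$
(k+1)\rho^k\le\sum_{j=0}^kZ_j'Z_{k-j}'\le sZ_{k+s}\le s\rho^{k+s+s_0}.
$$
This is false for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weak}]
For $f\in\P$ let
$$
\|f\|_k=\frac1{Z_k}\sum_{n<p^k}\wt(f\Phi^n)\le\wt(f).
$$
Choose a sequence of indices $k$ along which $\|f\|_k$ converges for every $f$, and call the limit $\|f\|$. Clearly $\|1\|=1$ and $\|\sigma^vf\|=\|f\|$. By \eqref{frob},
$$
\bigl|\,\|f\Phi\|_k-\|f\|_k\bigr|=\frac{|\wt(f\Phi^{p^k})-\wt(f)|}{Z_k}\le\frac{\wt(f)\wt(\Phi)}{Z_k},
$$
so $\|f\Phi\|=\|f\|$. If $f\ne0$ and $p^j$ exceeds the diameter of $\supp f$, the terms with $n$ divisible by $p^j$ give $\|f\|_k\ge Z_{k-j}/Z_k\ge1/Z_j$. Thus $\|f\|>0$.

\smallskip\noindent\emph{Construction.}
For $\tau>0$ let $\nu_\tau$ be the product measure under which each coordinate is set to $0$ with probability $e^{-\tau}$ and is otherwise chosen uniformly from $\F_p$. Then $\hat\nu_\tau(f)=e^{-\tau\wt(f)}$. The convolution of the measures $\Phi^n\nu_{t/Z_k}$, $0\le n<p^k$, has Fourier coefficients $e^{-t\|f\|_k}$. Along the chosen indices these convolutions converge to a measure $\mu_t$ with
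$$
\hat\mu_t(f)=e^{-t\|f\|}.
$$
This measure is invariant under the shifts and under $\Phi$. Since $\hat\mu_t(1)=e^{-t}$, the measures $\mu_t$ differ from each other and from $\lambda$.

\smallskip\noindent\emph{Full support.}
Fix a finite set $S\subset\Z^d$, and let $K_t\subset\F_p^S$ be the support of the distribution of $x_S$ under $\mu_t$. All Fourier coefficients are positive, so $0\in K_t$. Since $\mu_t*\mu_{t'}=\mu_{t+t'}$, we have $K_t+K_{t'}=K_{t+t'}$, and $K_t$ increases with $t$. By finiteness, $K_t$ equals one set $K_0$ for all small $t$. Then $K_0+K_0=K_0$, so $K_t=K_0$ for all $t$. As $\mu_t\to\lambda$ when $t\to\infty$, we get $K_0=\F_p^S$.

\smallskip\noindent\emph{Weak mixing.}
Fix $v\ne0$ and $f,g\in\P$, and put $\Delta(i)=\|f\|+\|g\|-\|f+\sigma^{iv}g\|\ge0$. Then
$$
\Bigl|\int\chi_f\cdot(\chi_g\circ\sigma^{iv})\,d\mu_t-\hat\mu_t(f)\hat\mu_t(g)\Bigr|\le t\Delta(i).
$$
Characters span a dense subspace of $L^2(\mu_t)$, so it suffices to show that the Ces\`aro means of $\Delta$ tend to zero. As $\Delta\ge0$, it is enough to consider means of length $p^r$.

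The weight of a sum is at least the sum of the weights minus twice the overlap of the supports. Hence
\begin{equation}\label{overlap}
\Delta(i)\le2\limsup_{k\to\infty}\ \sum_{\alpha\in\supp f}\ \sum_{\alpha'\in\supp g}\ \frac1{Z_k}\sum_{n<p^k}\bigl|S_n\cap(S_n+iv+\alpha'-\alpha)\bigr|,
\end{equation}
and the same estimate holds for averages over $i$, with the averaging inside the upper limit.

Fix $z\in\Z^d$, $s\ge s_0$, $k\ge r$, and a coordinate $l$ with $v_l\ne0$. Suppose that the digits of $n$ in the positions $j,\dots,j+s-1$ are zero, where $j+s\le r$. By \eqref{supp}, $S_n\subset[-Wp^j,Wp^j]^d+p^{j+s}\Z^d$. So $S_n$ can meet $S_n+iv+z$ only if $iv_l+z_l$ lies in one of at most $5Wp^j$ residue classes modulo $p^{j+s}$. This happens for a proportion at most $5W|v_l|p^{-s}$ of the integers $i\in[0,p^r)$. The remaining $n<p^k$ have no $s$ consecutive zeros among their lowest $r$ digits. By \eqref{supp} and \eqref{growth}, the sum of $|S_n|$ over them is at most $Z_r'Z_{k-r}\le Z'_r\rho^{s_0-r}Z_k$. Altogether,
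$$
\frac1{p^r}\sum_{i<p^r}\Delta(i)\le2\wt(f)\wt(g)\bigl(5W|v_l|p^{-s}+Z_r'\rho^{s_0-r}\bigr).
$$
Let $r\to\infty$, using Lemma~\ref{runs}, and then let $s\to\infty$.
\end{proof}

\begin{rem}
For Ledrappier's automaton on $\F_2^\Z$, weak mixing in Theorem~\ref{weak} cannot be improved to mixing. This follows from a known argument (cf.~\cite{Si}). If $\mu$ is mixing and $\Phi$-invariant, then $\hat\mu(f)=\hat\mu(f+\sigma^{2^k}f)\to\hat\mu(f)^2$. So $\hat\mu$ takes only the values $0$ and $1$, and $\mu$ is the Haar measure of a closed shift-invariant subgroup. Such a subgroup is either finite or the whole group \cite[Section~6.4]{BD}.
\end{rem}

\subsection{Some open problems}
Theorem~\ref{main} gives a sufficient condition, and some measures of entropy zero are randomized too \cite{PY3}. Our proof also uses that the alphabet has prime order. This leaves the following questions.
\begin{enumerate}
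\item Does Ledrappier's automaton randomize every nonatomic mixing measure?
\item What is the correct form of Theorem~\ref{main} for an arbitrary finite abelian alphabet and the automata considered in \cite{HST}?
\item For a given $\Phi$, is there one set of times of density one along which all measures of completely positive entropy converge to $\lambda$?
\end{enumerate}

\end{document}
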